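# The Bollobás–Erdős and Fujita–Magnant conjectures for large complete graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n$ be large. We prove that an edge-coloured $K_n$ has a properly coloured Hamilton cycle whenever every vertex sees at least three colours and no colour occupies more than half of the edges at a vertex. This implies the 1976 conjecture of Bollobás and Erdős for large $n$. We also prove the conjecture of Fujita and Magnant for large $n$: if every vertex sees at least $(n+1)/2$ colours, then every vertex lies on a properly coloured cycle of every length from $3$ to $n$.

## 1. Introduction

Let $c$ be an edge-colouring of $K_n$. A path or cycle is *properly coloured* (PC) if adjacent edges have different colours. Let $\Delta_{\rm mon}$ be the largest number of edges of one colour at one vertex, and let $\delta^c$ be the least number of colours seen by a vertex.

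Bollobás and Erdős [4] conjectured that $\Delta_{\rm mon}<\lfloor n/2\rfloor$ forces a PC Hamilton cycle. They proved that $\Delta_{\rm mon}\le n/69$ suffices. This was improved to $n/17$ by Chen and Daykin [5], to $n/7$ by Shearer [16], and to $(1-1/\sqrt2-o(1))n$ by Alon and Gutin [1]. The best previous bound is $(1/2-o(1))n$, due to Lo [13]. Behague, Di Braccio, Granet and Lo [3] recently extended this asymptotic result to incompatibility systems.

Fujita and Magnant [8] conjectured that if $\delta^c\ge(n+1)/2$, then every vertex lies on a PC cycle of every length $3\le \ell\le n$. They proved this for $\ell=3,4$. Li, Broersma, Xu and Zhang [11] showed that every vertex lies on a PC cycle of length at least $\delta^c$. The conjecture is also known under extra restrictions on monochromatic triangles [6, 7]. For general colourings, [13] gives a PC Hamilton cycle when $\delta^c\ge(1/2+o(1))n$.

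We prove both conjectures, with their exact bounds, for all large $n$.

**Theorem 1.** *There is $n_0$ such that every edge-coloured $K_n$ with $n\ge n_0$, $\Delta_{\rm mon}\le (n-1)/2$ and $\delta^c\ge3$ has a PC Hamilton cycle.*

The condition $\Delta_{\rm mon}<\lfloor n/2\rfloor$ implies both hypotheses, so Theorem 1 contains the Bollobás–Erdős conjecture for $n\ge n_0$. For odd $n$ it is stronger.

**Theorem 2.** *There is $n_0$ such that in every edge-coloured $K_n$ with $n\ge n_0$ and $\delta^c\ge (n+1)/2$, every vertex lies on a PC cycle of every length $3\le\ell\le n$.*

We do not compute $n_0$, and small $n$ remain open.

Known examples show that the hypotheses are sharp. Add a source to a regular or nearly regular tournament on $n-1$ vertices, and colour each arc by its head (see [8, 13]). Then $\Delta_{\rm mon}=\lceil n/2\rceil$ and $\delta^c=\lfloor n/2\rfloor$, but the source is on no PC cycle. The condition $\delta^c\ge3$ cannot be dropped, since $K_{4k+1}$ splits into two $2k$-regular colour classes and then has no PC cycle of odd length [4].

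**Method.** Our proof has parallels with two ideas in Lo's edge-coloured Dirac theorem [12]. The first is to absorb small families of PC paths into a PC cycle, adapting the method of [15]. The second is to record properness separately at the two ends of an edge in an auxiliary graph, where counting finds an edge that is acceptable at both ends.

Setting aside an absorbing cycle costs a linear term in the degree condition; in our proof, almost the whole graph plays the role of the absorber. It absorbs every small family of paths that satisfies some parity conditions and at most one linear equation (Section 3). Our auxiliary graph is *exactly* regular, which lets us meet these conditions without loss (Section 4). Sections 5 and 6 prove Theorem 2, the latter using Lo's colour neighbourhoods and an argument resembling his count of directed 2-cycles. Splitting vertices to encode alternating cycles is classical (see [2, Chapter 16]). Our decomposition of the auxiliary graph is modelled on the robust components of [9].

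**Tools.** Besides the inequalities of Markov, Hoeffding and McDiarmid, and the cases $\ell=3,4$ from [8], we use one result. An $m$-vertex digraph is a *robust $(\nu,\xi)$-outexpander* if, for every vertex set $S$ with $\xi m\le|S|\le(1-\xi)m$, at least $|S|+\nu m$ vertices have at least $\nu m$ in-neighbours in $S$.

**Theorem A** (Kühn, Osthus and Treglown [10]; see also [14]). *For every $\eta>0$ there is $\xi>0$ such that the following holds for every $\nu\in(0,\xi]$ and all sufficiently large $m$. Every $m$-vertex robust $(\nu,\xi)$-outexpander with all in- and out-degrees at least $\eta m$ has a directed Hamilton cycle.*

**Conventions.** We argue with a sequence of counterexamples with $n\to\infty$ and pass to subsequences freely. Asymptotic notation refers to this sequence and is uniform over vertices. "Almost all" allows $o(n)$ exceptional vertices or $o(n^2)$ exceptional pairs. Put
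$$d=(n-1)/2,\qquad \gamma=10^{-4}.$$
Throughout, $\Delta_{\rm mon}\le d$ and $\delta^c\ge 3$. This also holds in Theorem 2, because $\Delta_{\rm mon}+\delta^c\le n$.

## 2. A regular auxiliary graph

### Ports and links

A *bundle* at a vertex $v$ is the set of all edges at $v$ whose colours lie in some given set. Partition the edges at each $v$ into exactly three nonempty bundles of size at most $d$, called *classes*. To do so, start with the single colours and merge the two smallest bundles as long as there are at least four.

A *frame* declares one class $W_v$ at each vertex $v$ to be *wild*. The other two classes are the *ports* of $v$. Let $P$ be the set of all $2n$ ports. For a port $p$ and an edge $e$ at $v$, put
$$\pi(p)=\frac{d-|p|}{|W_v|},\qquad 
\lambda(p,e)=\begin{cases}1&e\in p,\\ \pi(p)&e\in W_v,\\0&\text{otherwise.}\end{cases}$$
If $p,p'$ are the ports of $v$, then $\pi(p)+\pi(p')=1$. Hence $\lambda(p,e)+\lambda(p',e)=1$. Also $\sum_e\lambda(p,e)=d$.

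Ports $p$ at $u$ and $q$ at $v\ne u$ form a *link* over the edge $uv$ if $uv\in p\cup W_u$ and $uv\in q\cup W_v$. Its *weight* is $w(pq)=\lambda(p,uv)\lambda(q,uv)$, which may be zero. All other pairs have weight zero. Write $w(S,T)=\sum_{p\in S,q\in T}w(pq)$. Then
$$w(p,P)=d\text{ for every port }p,\quad\text{and the links over any edge have total weight }1.\tag{1}$$

A link is *wild at $v$* if its edge lies in $W_v$. We can then *switch* it at $v$: replacing its port at $v$ by the other port gives another link over the same edge.

For a set $X$ of edges at $u$ and a set $L\subseteq P$, define the *reach*
$$r(X,L)=\sum_{uv\in X}\ \sum_{q\in L\text{ at }v}\lambda(q,uv).$$
Thus $r(X,P)=|X|$, and $w(p,L)=r(p,L)+\pi(p)\,r(W_u,L)$ for a port $p$ at $u$.

In the *initial frame*, $W_v$ is a smallest class at $v$. So $|W_v|\le 2d/3$ and every port has size at least $d/2$. We use this frame everywhere except in Section 4.

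### Cells and blocks

Consider partitions of $P$ into *cells* of size $\Omega(n)$, equipped with an involution $L\mapsto\bar L$ on the cells, such that
$$\sum_L w(L,P\setminus\bar L)=o(n^2).\tag{2}$$
The partition with one cell qualifies. In any such partition, some port of $\bar L$ sends weight $d-o(n)$ to $L$. So (1) gives
$$\text{at least }n/2-o(n)\text{ vertices have a port in any given cell.}\tag{3}$$
There are therefore at most four cells. Fix a subsequence and a partition with the largest possible number of cells.

**Lemma 3.** *For every $\alpha>0$ there is $\beta>0$ such that the following holds for large $n$. If $L$ is a cell, $S\subseteq L$, $T\subseteq\bar L$ and $\alpha n\le |S|+|T|\le |L|+|\bar L|-\alpha n$, then*
$$w(S,\bar L\setminus T)+w(L\setminus S,T)\ge\beta n^2.$$

*Proof.* Otherwise the left side is $o(n^2)$ along a subsequence. By (1) and (2), both $d|S|$ and $d|T|$ equal $w(S,T)+o(n^2)$, so $|S|=|T|+o(n)$. Likewise $|L\setminus S|=|\bar L\setminus T|+o(n)$. Hence all four sets have size $\Omega(n)$.

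If $L\ne\bar L$, replace $L,\bar L$ by these four sets, pairing $S$ with $T$ and $L\setminus S$ with $\bar L\setminus T$. This contradicts maximality.

If $L=\bar L$, split $L$ into $S\cap T$, $L\setminus(S\cup T)$, $S\setminus T$ and $T\setminus S$. Pair each of the first two with itself, and the last two with each other. Then (2) still holds, and the last two sets differ in size by $o(n)$. Merge any sets of size $o(n)$ into another cell. At least two of the sets remain, because $S$ and $L\setminus S$ have size $\Omega(n)$. This again contradicts maximality. ∎

A cell $L$ is *plain* if $L=\bar L$. The sets $L\cup\bar L$ are *blocks*, and a block with two cells is *double*. The *type* of a vertex is the unordered pair $LM$ of cells containing its ports, where possibly $L=M$. We may assume that each type has either $o(n)$ or $\Omega(n)$ vertices. In the latter case it is *common*. Every cell occurs in a common type.

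**Lemma 4.**

(a) *Any two common types meet a common block. If $L\ne\bar L$, then $LL$ is not common.*

(b) *There are at most three blocks, and at most one of them is double.*

(c) *If there are three blocks, then every common type meets two blocks.*

*Proof.* Let $\tau,\tau'$ be common types, possibly equal. By (1) and (2), there is a cell $L$ in $\tau$ with $\bar L$ in $\tau'$. This gives (a).

If (b) fails, there are four plain cells or two double blocks. By (3), each cell has size $n/2+o(n)$ and no type $LL$ is common. Since $w(L,\bar L)=n^2/4-o(n^2)$, almost all pairs in $L\times \bar L$ have weight $1-o(1)$. Take a common type $LM$. Either $L,M$ are both plain, or $M=\bar L$ by the first paragraph. In both cases, almost every edge between vertices of this type carries two links of weight $1-o(1)$. This contradicts (1).

For (c), suppose that a common type meets only the block $K_1$. By (a), almost every vertex has a port in $K_1$. By (3), each of the other two blocks contains the second port of at least $n/2-o(n)$ of these vertices. So only $o(n)$ vertices have both ports in $K_1$, a contradiction. ∎

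If there is a double block, we call its cells $A$ and $B$. The letter $C$ always denotes a plain cell.

A vertex is *good* if its type is common and each of its ports $p$ satisfies $w(p,P\setminus\bar L)\le\varepsilon_n n$, where $L$ is the cell of $p$. By (2), we can choose $\varepsilon_n\to0$ so that almost all vertices are good.

## 3. The absorbing lemma

A *socket* at $v$ is a bundle $X$ at $v$ together with a cell $L$, its *label*, such that $r(X,\bar L)\ge\gamma n/2$. This reach always refers to the initial frame and cells. A port $p\in L$ of a good vertex is a socket with label $L$, since $r(p,\bar L)\ge n/4-o(n)$.

A *piece* is one of the following:

- a single vertex with two disjoint sockets;
- a PC path with at least one edge, together with a socket at each end that does not contain the path's edge at that end.

A *plan* consists of a family $\mathcal Q$ of vertex-disjoint pieces covering $o(n)$ vertices, and an integer $m_\tau\le n_\tau$ for each common type $\tau$. Here $n_\tau$ counts the good vertices of type $\tau$ outside $\mathcal Q$. We require $m_\tau=\theta n_\tau+o(n)$ for a constant $\theta\in(0,1]$ independent of $\tau$. The *length* of the plan is $|V(\mathcal Q)|+\sum_\tau m_\tau$.

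Let $b(L)$ count the occurrences of the label $L$ among the sockets of $\mathcal Q$ and among $m_\tau$ copies of each common type $\tau$. The plan is *balanced* if $b(C)$ is even for every plain cell $C$, and $b(A)=b(B)$ if there is a double block.

**Lemma 5.** *For every balanced plan, there is a PC cycle that has the length of the plan and contains all its pieces.*

*Proof.* **Step 1: random choices.** Let $G$ be the set of good vertices outside $\mathcal Q$. Each $v\in G$ makes three choices, and all choices are independent.

- It is *selected* with probability $\theta$.
- It names a uniformly random port as its *exit*, and the other as its *entry*.
- It attaches $W_v$ to one port, choosing $p$ with probability $\pi(p)$.

Write $\hat p=p\cup W_v$ if $W_v$ is attached to $p$, and $\hat p=p$ otherwise. A selected vertex is regarded as a piece with the two sockets $\hat p$.

There is one exception. Suppose that $A,B$ are the only cells and every piece of $\mathcal Q$ has one socket of each label. By Lemma 4(a), all good vertices have type $AB$. In this *one-way case*, the exit of every piece is its socket labelled $A$.

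For each cell $L$, let $H_L$ be the bipartite graph between the exits labelled $L$ and the entries labelled $\bar L$. Sockets at $u$ and $v$ are adjacent if both contain the edge $uv$. In the one-way case we consider only $H_A$. A port at a vertex of $G$ with the appropriate label appears on a given side of $H_L$ with probability $\kappa=\theta/2$, or $\kappa=\theta$ in the one-way case.

With probability $1-o(1)$, the number of selected vertices of each type and orientation is within $o(n)$ of its mean. Add or remove $o(n)$ vertices so that exactly $m_\tau$ vertices of type $\tau$ are selected, and add the pieces of $\mathcal Q$.

Outside the one-way case, we now correct the orientations. Form a multigraph on the blocks, with one edge for each piece, joining the blocks of its two labels. All degrees are even, by balance. Set aside $\mathcal Q$ and $o(n)$ further pieces so that, between any two distinct blocks, equally many remaining edges point in each direction. The edges set aside form a multigraph with even degrees. Give it an Eulerian orientation.

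Each block now has equally many exits and entries. Together with $b(A)=b(B)$, this shows that the two sides of each $H_L$ have the same size, which is $\Omega(n)$.

**Step 2: three properties.** We claim that with probability $1-o(1)$, every $H_L$ has the following properties.

- **(H1)** Its minimum degree is $\Omega(n)$.
- **(H2)** Its edges can be given weights in $[1/9,4]$ so that the weighted degrees satisfy $\sum_x|\deg(x)-\kappa d|=o(n^2)$.
- **(H3)** Any two of its exits at vertices of $G$ are joined by $\Omega(n^{j-1})$ paths of length $j$, for some $j=O(1)$.

The corrections in Step 1 affect only $o(n)$ pieces, so they do not disturb the estimates below.

For (H1), consider any socket of $\mathcal Q$ or any port at a vertex of $G$, say $X$ with label $L$. Whether it is used as an exit or an entry, the number of its neighbours through edges of $X$ is a sum of independent indicators with mean $\kappa\, r(X,\bar L)-o(n)$. Apply Hoeffding's inequality and a union bound.

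For (H2), suppose that $v\in G$ has ports $p,p'$ and attaches $W_v$ to $p$. Define
$$\mu_v(e)=1\ \text{ on }W_v,\qquad \mu_v(e)=\frac{d-|W_v|}{|p|}\ \text{ on }p,\qquad \mu_v(e)=\frac d{|p'|}\ \text{ on }p'.$$
These values lie in $[1/3,2]$, and they sum to $d$ on each of $\hat p,\hat p'$. For either port $q$ of $v$,
$$\mathbb E\big[\mu_v(e)\mathbf 1_{e\in\hat q}\big]=\lambda(q,e).$$
This is immediate for $e\notin q$. For $e\in q$, note that $\mu_v$ is constant on $q$ and its expected sum over $q$ is $d-\pi(q)|W_v|=|q|$.

Give an edge of $H_L$ over $uv$ the weight $\mu_u(uv)\mu_v(uv)$, taking $\mu=1$ outside $G$. Let $p\in L$ be an exit at $u\in G$. Given the choices at $u$, its weighted degree is a sum of independent bounded variables with mean $\kappa(d-Z_p)+o(n)$, where
$$Z_p=\sum_{uv\in\hat p}\mu_u(uv)\sum_{q\notin\bar L\text{ at }v}\lambda(q,uv)\ge0.$$
We have $\mathbb EZ_p=w(p,P\setminus\bar L)=o(n)$. Entries are treated in the same way. The inequalities of Hoeffding and Markov now give (H2).

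For (H3), let $\Gamma$ be the bipartite graph between disjoint copies of $L$ and $\bar L$ formed by the links of weight at least $\beta_0$. By Lemma 3, we can choose a constant $\beta_0\in(0,1/20)$ so that every cut of $\Gamma$ with at least $n/20$ nodes on each side has at least $\beta_0n^2$ edges.

For a port $p\in L$ at a good vertex $u$, let $Y(p)$ consist of its $\Gamma$-neighbours along links that are not wild at $u$. Since $r(p,\bar L)\ge n/4-o(n)$, we have $|Y(p)|\ge n/8$.

Fix two such ports $p,p'$ at distinct vertices. Start with $Y(p)$, and repeatedly add all nodes with at least $\beta_0n/8$ neighbours in the current set. While at least $n/20$ nodes remain outside, each round adds at least $\beta_0n/4$ nodes. So after $O(1)$ rounds the set contains $\Omega(n)$ nodes of $Y(p')$. Tracing back through the rounds and using the pigeonhole principle, we obtain $\Omega(n^{j-1})$ walks in $\Gamma$ from $p$ to $p'$ of some length $j=O(1)$. Their first edges lie in $p$ and their last edges lie in $p'$.

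All but $o(n^{j-1})$ of these walks have their ports at distinct vertices, with the internal ones in $G$. For such a walk, each internal port lands on the correct side of $H_L$ with probability $\kappa$. If it needs the wild class, it receives it with probability at least $\beta_0$. So the expected number of surviving walks is $\Omega(n^{j-1})$. The choices at one vertex change this number by $O(n^{j-2})$. McDiarmid's inequality and a union bound give (H3).

Fix an outcome with all these properties.

**Step 3: expansion.** Let $U$ and $U'$ be the exit and entry sides of $H_L$, each of size $m$. For a bijection $\varphi:U'\to U$, form a digraph on $U$ with an arc $p\to\varphi(q)$ for each edge $pq$ of $H_L$, omitting loops. We claim that
$$\text{this digraph has a Hamilton cycle, for every }\varphi.\tag{4}$$

By (H1), it satisfies the degree condition of Theorem A for some $\eta>0$. Take the corresponding $\xi$ and a small constant $\nu>0$. Let $S\subseteq U$ satisfy $\xi m\le|S|\le(1-\xi)m$, and let $T\subseteq U'$ consist of the nodes with at least $2\nu m$ neighbours in $S$. It suffices to show that $|T|\ge|S|+\nu m$.

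Suppose not. In the weighting of (H2), the weight between $S$ and $U'\setminus T$ is at most $8\nu m^2$. Hence the weight between $U\setminus S$ and $T$ is at most $\kappa d\nu m+8\nu m^2+o(n^2)$. So $O(\nu n^2)$ edges leave $S\cup T$.

By (H3), for some bounded $j$ there are $\Omega(n^{j+1})$ paths of length $j$ from $S$ to $U\setminus S$. Each uses an edge leaving $S\cup T$, and each edge lies on $O(n^{j-1})$ of them. So $\Omega(n^2)$ edges leave $S\cup T$. The implied constants do not depend on $\nu$, so this is a contradiction for small $\nu$. This proves (4).

**Step 4: merging.** By (4), each $H_L$ has a perfect matching. These matchings arrange the pieces into directed cycles.

Treat the graphs $H_L$ in turn. Deleting the matching of $H_L$ breaks the cycles that use it into segments, each running from an entry in $U'$ to an exit in $U$. This defines a bijection $\varphi$. By (4), a new perfect matching of $H_L$ joins all these segments into one cycle. Pieces that were on a common cycle remain so. At the end, the matching of each $H_L$ lies on a single cycle $F_L$, and every cycle is some $F_L$.

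In the one-way case there is therefore only one cycle. Otherwise, note that a piece with entry label $L$ and exit label $M$ forces $F_{\bar L}=F_M$. Every common type $LM$ occurs in both orientations, so $F_{\bar L}=F_M$ and $F_{\bar M}=F_L$. By Lemma 4(a), the common types connect all the blocks. So if there is a plain cell $C$, then every $F_L$ equals $F_C$. If there is none, then some piece has labels $AA$ or $BB$, and $F_A=F_B$.

Thus all pieces lie on one cycle. It is PC by the definition of a piece. ∎

## 4. Exact balancing and the proof of Theorem 1

Theorem 1 follows from Lemma 5 and the next proposition.

**Proposition 6.** *There is a balanced plan of length $n$.*

A *state* is a frame together with a labelling of its ports by cells, such that every port is a socket, and the frame and labels agree with the initial ones at almost all vertices. States exist: keep the initial frame, and give each port $p$ of a vertex that is not good a label $L$ with $r(p,\bar L)\ge|p|/4$.

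In this section, links, weights, reaches and types refer to the current state. We identify a cell with the set of ports bearing its label. Identity (1) holds in every frame. Altering one vertex changes any reach by at most $1$, so current and initial reaches differ by $o(n)$.

A set $R$ of links is *admissible* if

- no two of its links share a port,
- no two of its links are wild at the same vertex, and
- the underlying edges contain no cycle.

The first two conditions imply that the underlying edges are distinct, and that two of them at a common vertex lie in different classes. So $R$ forms vertex-disjoint PC paths. With the unused ports at their ends, these paths are pieces.

It suffices to find a state and an admissible set $R$ of $o(n)$ links that leaves an even number of unused ports in each plain cell, and equally many in $A$ and $B$. Indeed, let $\mathcal Q$ consist of the paths of $R$ and, as one-vertex pieces, all other vertices that are altered or not good. Then take $m_\tau=n_\tau$.

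**Lemma 7.** *In any state there is an admissible set $R_0$ that leaves an even number of unused ports in each block and has one of the following forms.*

(i) *It is empty, or it is one link between different blocks.*

(ii) *There are three blocks $K_1,K_2,K_3$ and no $K_1K_2$-link, and $R_0$ consists of a $K_1K_3$-link and a $K_2K_3$-link.*

*In case (ii), we can also ensure that the edges of $R_0$ do not form a triangle with a prescribed edge $f$.*

*Proof.* The total number of ports is even. So we may assume that exactly two blocks $K_1,K_2$ have odd size and that there is no $K_1K_2$-link.

Call a vertex *mixed* if its ports lie in different blocks. For each mixed vertex $v$, fix an edge $e_v\in W_v$. Some port $q_v$ at the other end of $e_v$ is linked to both ports of $v$. If there were only two blocks, Lemma 4(a) would provide a mixed vertex, and hence a $K_1K_2$-link. So there are three blocks. By Lemma 4(c), almost all vertices are mixed.

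For $i=1,2$, let $E_i$ be the set of edges carrying a $K_iK_3$-link. If a mixed vertex $v$ has a port in $K_i$, then $e_v\in E_i$. Indeed, either $q_v\in K_3$, or $q_v\in K_i$ and the other port of $v$ must lie in $K_3$. In particular, $|E_i|=\Omega(n)$.

If an edge of $E_1$ is disjoint from an edge of $E_2$, we are done. Otherwise, some vertex $z$ lies on $\Omega(n)$ edges of $E_1$. Then every edge of $E_2$ contains $z$, and in turn so does every edge of $E_1$. Hence $e_v=vz$ for all mixed $v\ne z$.

Partition these vertices $v$ in two ways: by the pair of blocks they meet, and by the class at $z$ containing $vz$. Each partition has at least two parts of size $\Omega(n)$. So two parts of their common refinement, both of size $\Omega(n)$, are separated by both partitions. Choose $v,v'$ from these two parts with $vv'\ne f$.

The edges $zv,zv'$ lie in different classes at $z$, so they can be assigned to different ports of $z$. At each of $v,v'$ we may use either port. This gives four admissible pairs of links. Since $v,v'$ meet different pairs of blocks, the numbers of ports used in $K_1,K_2,K_3$ realise all four parity vectors of even sum. Choose the pair giving $(1,1,0)$. As there is no $K_1K_2$-link, this pair has the form (ii). ∎

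*Proof of Proposition 6.* If all cells are plain, Lemma 7 suffices. So assume that there is a double block $A\cup B$.

Let $\sigma$ be $1$ on $A$, $-1$ on $B$, and $0$ on plain cells. The *value* of a link $pq$ is $\sigma(p)+\sigma(q)$. Put $t=|A|-|B|$. By (1) and (2), $t=o(n)$ in every state. Moreover, (1) gives the exact identity
$$\sum_{\text{links }pq}w(pq)\big(\sigma(p)+\sigma(q)\big)=dt.\tag{5}$$

Suppose that $p$ is a port at $v$, that $X\in\{p,W_v\}$, and that $r(X,L)\ge\gamma n$ for a cell $L$. A *move* replaces $p$ by the port $X$ with label $\bar L$. If $X=W_v$, then $p$ becomes the wild class. The move decreases $t$ by $\sigma(p)+\sigma(L)$.

Perform moves that reduce $|t|$ for as long as possible. There are $o(n)$ of them, so the result is a state. By symmetry, assume $t\ge0$. Then for every port $p$, at $v$ say, and every cell $L$,
$$0<\sigma(p)+\sigma(L)\le t\quad\Longrightarrow\quad r(p,L)<\gamma n\ \text{ and }\ r(W_v,L)<\gamma n.\tag{6}$$

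Take $R_0$ from Lemma 7, and let $s\in[-2,2]$ be its total value. The excess of unused $A$-ports over unused $B$-ports is $t'=t-s$, which is even. If $t\ge1$, then $t'\ge0$. If $t=0$, we may exchange $A$ and $B$ to get $t'\ge0$. We are done if $t'=0$, so assume $2\le t'\le t+2$.

There are at most three *kinds* of links of positive value: $AA$, and $AC$ for each plain cell $C$. If $t\ge1$, then by (5) some kind has total weight at least $dt/6$.

Suppose that this kind has value at most $t$. By (6), its links at any one vertex have total weight less than $4\gamma n$. We can therefore greedily choose $t+2$ links of this kind, vertex-disjoint from each other and from $R_0$. Indeed, before each choice at most $4+2(t+1)\le8t$ vertices are occupied, and $32\gamma tn<dt/6$. Add to $R_0$ either $t'/2$ of these links, if the kind is $AA$, or $t'$ of them, if it is $AC$. Since $t'$ is even, this gives the required set $R$.

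This settles $t\ge2$. From now on $t\le1$, so $t'=2$ and $s<0$. In particular, $R_0$ uses no port of $A$. We may also assume that
$$\text{no link of }R_0\text{ is wild at a vertex of type }AB,\tag{7}$$
since switching such a link from $B$ to $A$ would finish the proof.

**Case $t=1$.** By the greedy argument, we may assume that the $AA$-links have total weight at least $d/6$. It suffices to add one of them to $R_0$.

An $AA$-link can be added unless both its vertices lie on $R_0$, or it is wild at a vertex $z$ where a link of $R_0$ is also wild. The first possibility accounts for weight $O(1)$. In the second, $z$ has type $AC$ by (7). Applying (6) to its $C$-port gives $r(W_z,A)<\gamma n$. There are at most four such vertices $z$. So the excluded weight is at most $4\gamma n+O(1)<d/6$, and a suitable link exists.

**Case $t=0$.** Now $s=-2$. By Lemma 7, there are two plain cells $C_1,C_2$, both of odd size, and there is no $C_1C_2$-link. Moreover $R_0=\{h_1,h_2\}$, where $h_i$ is a $BC_i$-link.

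First suppose that there is an $AC_i$-link $g$. The set $\{g,h_{3-i}\}$ has value $0$, has the correct parities, and repeats no port. So we are done unless both its links are wild at some vertex $z$.

By (7), the type of $z$ is not $AB$. It is not $AC_{3-i}$ or $BC_i$, since switching $g$ or $h_{3-i}$, respectively, would give a $C_1C_2$-link. Thus $z$ has type $C_1C_2$ and is the $C_i$-end of $g$. Switch $g$ at $z$ to obtain an $AC_{3-i}$-link $g'$. By the same argument, $\{g',h_i\}$ works unless $h_i$ is wild at $z$. But $h_1$ and $h_2$ are not both wild at $z$, so we are done.

Now suppose that there is no $AC_1$-link or $AC_2$-link. We claim that there is an $AA$-link. If not, (5) shows that every link of negative value has weight zero. So each port of $C_i$ sends all its weight to $C_i$. By (1), at least $d+1$ vertices have a port in $C_i$. Since $2(d+1)>n$, some vertex $z$ has type $C_1C_2$. Take a link of positive weight over an edge of $W_z$. It lies within $C_1$ or within $C_2$, so switching it at $z$ gives a $C_1C_2$-link. This contradiction proves the claim.

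Let $g$ be an $AA$-link. By Lemma 7, we can choose $R_0=\{h_1,h_2\}$ afresh so that it forms no triangle with $g$. Again $h_i$ is a $BC_i$-link. If $g$ and $h_i$ were wild at a common vertex, then switching one of them would give an $AC_i$-link. So $\{g,h_1,h_2\}$ is admissible. It has value $0$ and the correct parities, as required. ∎

This completes the proof of Theorem 1.

## 5. Theorem 2: long cycles

Assume $\delta^c\ge(n+1)/2$, and suppose that the vertex $v$ lies on no PC cycle of length $\ell$. By [8], $\ell\ge5$. We may assume that $\ell/n\to\theta$. This section treats $\theta>0$. By Lemma 5, it suffices to find a balanced plan of length $\ell$ with $v\in V(\mathcal Q)$.

Let $u$ be a good vertex of type $LM$. Take at least $n/2$ edges of distinct colours at $u$. Their reach outside $\bar L\cup\bar M$ is $o(n)$, so their reach into one of these cells, say $\bar L$, is at least $n/5$. Split them into two sets, each with reach at least $n/11$ into $\bar L$. Their colours define two disjoint sockets at $u$, both labelled $L$. We say that $u$ *converts to* $L$. For each common type, fix one of its cells to which at least half of its good vertices convert.

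Start with the plan of Proposition 6, and move $v$ into $\mathcal Q$ if necessary. Let $\sigma(\tau)$ be the number of $A$'s minus the number of $B$'s in the type $\tau$. For common types, $\sigma(\tau)\in\{-1,0,1\}$ by Lemma 4(a). By balance, $\sum n_\tau\sigma(\tau)=o(n)$.

Put $k_\tau=2\lfloor(1-\ell/n)n_\tau/2\rfloor$. The sum $\sum k_\tau\sigma(\tau)$ is even and is $o(n)$. Decrease some of the $k_\tau$ in steps of two, by $o(n)$ in total, until this sum is zero. Setting $m_\tau=n_\tau-k_\tau$ gives a balanced plan whose length is at least $\ell$ and at most $\ell+o(n)$.

It remains to shorten a balanced plan by exactly one. To *drop* a vertex of type $\tau$, decrease $m_\tau$ by one. To *convert* a vertex of type $\tau$, move a suitable good vertex into $\mathcal Q$ with its two equally labelled sockets, and decrease $m_\tau$ by one. Conversion preserves the length.

1. If $AB$ is common, drop a vertex of this type.
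2. If some common type $LC$, with $C$ plain, converts to $L$, drop one vertex of this type and convert another. The only change to $b$ is that $b(C)$ falls by two.
3. Otherwise, every common type has the form $AC$ or $BC$ and converts to its plain cell. Choose common types $AC$ and $BC'$, where possibly $C=C'$. Drop one vertex of type $AC$ and convert another, then convert two vertices of type $BC'$. Both $b(A)$ and $b(B)$ fall by two, and $b(C')$ rises by two.

Each operation preserves balance and reduces the length by one. We need $o(n)$ operations and have $\Omega(n)$ suitable vertices. So we reach a balanced plan of length $\ell$, a contradiction.

## 6. Theorem 2: short cycles

Now let $5\le\ell=o(n)$. We first show that the colouring resembles one obtained from a tournament, and then finish with an exact count. A *digon* is a directed 2-cycle.

**Observation 8.** *In a digraph on at most $n$ vertices, there are no sets $Y,J$ with $|Y|=\Omega(n)$ such that almost every $y\in Y$ has out-neighbourhood $J$ and in-neighbourhood the complement of $J$, up to $o(n)$ vertices.*

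Indeed, almost all pairs $y,y'\in Y$ would satisfy $y'\in J\iff y\to y'\iff y\notin J$. But at least half of the ordered pairs have both members in $J$ or both outside it.

**Lemma 9.** *There are a set $U$ of $n-o(n)$ vertices with $v\notin U$, a digraph $T$ on $U$ without digons, and colours $h(u)$ for $u\in U$, such that:*

- *all in- and out-degrees of $T$ are $n/2+o(n)$;*
- *every arc $u\to u'$ satisfies $c(uu')=h(u')\ne h(u)$;*
- *the arcs leaving any one vertex have distinct colours.*

*Proof.* Greedily take a PC path $Q$ on $\ell-4$ vertices containing $v$. Let $x,x'$ be its ends, and let $V'$ be the set of vertices outside $Q$. Form a digraph $D$ on $V'$ by giving each vertex $n/2-o(n)$ out-arcs of distinct colours.

Choose $R\subseteq V'$ of size $n/2-o(n)$, joined to $x$ in distinct colours, none of which is used by $Q$ at $x$. Choose $R'$ likewise for $x'$, with $R'=R$ if $x=x'$. Delete the arcs $a\to u$ with $a\in R$ and $c(au)=c(xa)$, and likewise for $R'$.

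Let $S$ be the set of vertices receiving at least five arcs from $R$. If all but at most two of the arcs from $R$ to $u\in S$ have one colour, call this colour $f(u)$. Otherwise put $u$ in a set $\Phi$, and let $f(u)$ be a symbol that is not a colour. In either case, for each colour $k\ne f(u)$, at least three arcs from $R$ to $u$ avoid $k$. Define $S',f',\Phi'$ from $R'$ in the same way. Then
$$c(uu')\in\{f(u),f'(u')\}\quad\text{for all distinct }u\in S,\ u'\in S'.\tag{8}$$
Otherwise we could choose $a\in R$ and $a'\in R'$ so that $xauu'a'x'$ completes $Q$ to a PC cycle of length $\ell$.

By (8) and symmetry, we may assume $|\Phi'|\le1$. Remove $\Phi'$ from $V'$ and from all the sets above. Then delete the following $O(n)$ arcs, together with their primed counterparts:

- the arcs from $R$ to $V'\setminus S$;
- the arcs from $R$ to any $u\in S\setminus\Phi$ that are not coloured $f(u)$;
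- the arcs leaving any $u\in S$ that are coloured $f(u)$.

Almost all out-degrees are still $n/2-o(n)$. By (8) and these deletions:

(i) There are no arcs from $R$ to $V'\setminus S$, from $R'$ to $V'\setminus S'$, or from $S'$ to $\Phi$.

(ii) No digon joins $S$ to $S'$.

(iii) No digon meets $R'$, and a digon with one end in $R$ has its other end in $\Phi$.

By (i), $|S'|\ge n/2-o(n)$. Let $W=V'\setminus(S\cup S'\cup R\cup R')$, and replace the out-neighbourhood of each vertex of $W$ by $R'$. By (i), no digon now meets $W$, and (i)–(iii) still hold.

By (ii) and (iii), a vertex of $(S\cap S')\setminus\Phi$ could form a digon only with a vertex of $W$. So it lies in no digon, and its in- and out-degree sum to at most $n$. Every other vertex has in-degree at most $n/2+o(n)$, by (i). Since the in-degrees and the out-degrees have the same sum, almost all in- and out-degrees are $n/2+o(n)$.

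By (iii), almost every vertex of $R'$ is therefore adjacent to almost all vertices. No arc goes from $R'$ to $V'\setminus S'$. So, up to $o(n)$ vertices, almost every vertex of $V'\setminus S'$ has out-neighbourhood $R'$ and in-neighbourhood $V'\setminus R'$. Observation 8 gives $|V'\setminus S'|=o(n)$.

By (i), the vertices of $\Phi$ now have in-degree $o(n)$, so $|\Phi|=o(n)$. Thus only $o(n^2)$ digons meet $R$, and the same argument gives $|V'\setminus S|=o(n)$.

Let $U\subseteq S\cap S'$ consist of $n-o(n)$ vertices with in- and out-degrees $n/2+o(n)$. Put $T=D[U]$ and $h=f'$. The required properties follow from (ii), (8) and the deletions. ∎

Directed paths in $T$ are PC. We also have the following connecting property.

**(C)** *If $X,Y\subseteq U$ have size $\Omega(n)$, $|Z|=o(n)$ and $3\le m=o(n)$, then $T-Z$ has a directed path on $m$ vertices from $X$ to $Y$.*

For $m=3$, fix $x\in X\setminus Z$. If there is no such path, then $N^-(y)\cap N^+(x)\subseteq Z$ for almost all $y\in Y$. By the degree conditions, this contradicts Observation 8 with $J=N^+(x)$. For larger $m$, choose the first $m-3$ vertices greedily and apply the case $m=3$ to the out-neighbourhood of the last one.

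For any vertex $x$ of $K_n$, put
$$I(x)=\{u\in U\setminus\{x\}:c(ux)\ne h(u)\}.$$

**Case 1: $|I(v)|=\Omega(n)$.** Since $\Delta_{\rm mon}\le d$, there are $\Omega(n^2)$ pairs $(x,y)\in U\times I(v)$ with $c(vx)\ne c(vy)$. A random bipartition of the colours therefore gives sets $X\subseteq U$ and $Y\subseteq I(v)$ of size $\Omega(n)$ that are joined to $v$ in disjoint sets of colours. By shrinking $X$, assume that $X\cap I(v)=\emptyset$ or $X\subseteq I(v)$.

In the first case, (C) gives a directed path on $\ell-1$ vertices from $X$ to $Y$. Together with $v$, it forms a PC cycle of length $\ell$.

In the second case, fix $a\in X$. By (C), there is a directed path $x\cdots y$ on $\ell-2$ vertices from $N^-(a)$ to $Y$ that avoids $a$. The cycle $vax\cdots yv$ has length $\ell$. It is PC because $a,y\in I(v)$ and the two arcs leaving $x$ have different colours.

**Case 2: $|I(v)|=o(n)$.** Let $U^*$ be the set of all vertices $x$ with $|I(x)|\ge n/10$. For $x\in U^*$, let $g(x)$ be a most frequent colour on the edges from $x$ to $I(x)$. For $x\in U$, the set $I(x)$ equals $N^-(x)$ up to $o(n)$ vertices. Hence $U\subseteq U^*$, and $g=h$ on $U$. Note that $v\notin U^*$.

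Each $x\in U^*$ has at least $(n-1)/2$ neighbours $y$ with $c(xy)\ne g(x)$. A vertex $y\notin U^*$ arises in this way for at most $|I(y)|+o(n)<|U^*|/2$ vertices $x$. So the number of such ordered pairs $(x,y)$ inside $U^*$ is strictly greater than
$$\frac{|U^*|(n-1)}2-\frac{(n-|U^*|)\,|U^*|}2=\binom{|U^*|}2.$$
Some pair is therefore counted in both orders. That is, there are $x,y\in U^*$ with $c(xy)\notin\{g(x),g(y)\}$.

At least $n/20$ vertices $b\in I(y)$ satisfy $c(by)\ne c(xy)$. Choose one outside $I(v)\cup\{x\}$. Likewise, at least $n/20$ vertices $a\in I(x)$ satisfy $c(ax)\ne c(xy)$. Working backwards, greedily build a directed path $a_1\cdots a_{\ell-4}$ in $T$ that ends at such a vertex. We can do this while avoiding $I(v)\cup\{x,y,b\}$ and the $o(n)$ vertices not adjacent to $b$ in $T$.

Since $a_1$ and $b$ are adjacent in $T$, we have $c(va_1)=h(a_1)\ne h(b)=c(vb)$. Hence
$$v\,a_1\cdots a_{\ell-4}\,x\,y\,b\,v$$
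is a PC cycle of length $\ell$.

Both cases contradict the choice of $v$ and $\ell$. This proves Theorem 2. ∎
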